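\documentclass[11pt,a4paper]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\bl}{{\boldsymbol\lambda}}
\title{Deformations of the Free Fermi Gas and\\ Entanglement Growth in the Lieb--Liniger Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Treating the repulsive Lieb--Liniger gas as a deformation of a free Fermi gas, we prove the
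quasiparticle formula for the growth of the entanglement entropy which was conjectured by Alba and
Calabrese, together with its inhomogeneous form due to Alba, Bertini and Fagotti. The result holds for
every coupling, every macroscopic time and every finite union of bounded intervals. It applies to
initial states made of pairs of opposite rapidities. We show that a Bose--Einstein condensate with
exponential density profile is such a state.
\end{abstract}
\tableofcontents

\section{Introduction}

After a quench, the entanglement entropy of an interval grows linearly in time and then saturates.
Calabrese and Cardy \cite{CC} explained this by pairs of quasiparticles which are emitted from a common
point and move apart. For interacting integrable models and initial states made of such pairs, Alba and
Calabrese \cite{AC1,AC2} conjectured that an interval of length $\ell$ has at time $t$ the entropy
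\begin{equation}\label{AC}
S\simeq\int dk\,s(k)\min\{2|v(k)|t,\ell\},\qquad t,\ell\gg1 .
\end{equation}
Here $s$ is the Yang--Yang entropy density of the stationary state and $v$ is the dressed velocity. In
inhomogeneous states the straight trajectories are to be replaced by the characteristics of generalized
hydrodynamics \cite{ABF}. One of the examples in \cite{AC2} is the Lieb--Liniger gas started from a
condensate.

Formula (\ref{AC}) has been derived for free fermions \cite{FC}, and the growth rate has been confirmed
exactly for solvable states of the Rule 54 cellular automaton \cite{KB}. For general integrable models
it is supported by numerics and by an argument which exchanges space and time \cite{BKALC}. To our
knowledge there is no proof for an interacting Hamiltonian. For the Lieb--Liniger gas, Doyon and
H\"ubner \cite{DH} proposed to identify the quasiparticles with wave packets. They point out that the
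sum over permutations in the Bethe wave function is left uncontrolled.

Our starting point is an idea of Alazzawi \cite{A}, which builds on \cite{GL,Le}. A model with
scattering function $S_2=-R^2$, $S_2(0)=-1$, is obtained from canonical anticommutation relations by
multiplying the creation operators with the second quantization of an analytic phase $R$. In \cite{A}
this serves to construct wedge-local relativistic fields. We use it to compare two tensor
factorizations of one Fock space: the one into regions of physical space, defined by the deformed
operators, and the one into regions of phase space, defined by the undeformed operators. We show that
passing from one to the other changes Schmidt ranks only by a subexponential factor. The entanglement of
the interacting gas can then be computed in the free one.

In this way we prove the formula of \cite{ABF} (Theorem \ref{main}) and deduce (\ref{AC}) (Corollary
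\ref{hom}). The initial states are first described by their Bethe amplitudes. We then show that they
include a product state in position space, the condensate with wave function $e^{-x/L}$ on the half-line
(Theorem \ref{bec}). For this state (\ref{AC}) holds in the regime $1\ll t,\ell\ll L$, with
$L\to\infty$ taken first.

Section \ref{free} collects what is needed about the free Fermi gas. The deformation is carried out and
analyzed in Section \ref{def}. Section \ref{concl} contains a summary and open questions.

\section{The free Fermi gas}\label{free}

\subsection{Pair kernels}

All objects depend on a length $L\to\infty$, and $C$ denotes constants independent of $L$. Let $\F$ be
the antisymmetric Fock space over $L^2(\R)$, with vacuum $\Omega$, number operator $\N$ and second
quantizations $\Gamma$, $d\Gamma$. One-particle vectors are written as functions of the position $y$ or
of the momentum $k$, with $\hat f(k)=(2\pi)^{-1/2}\int e^{-iky}f(y)\,dy$. Transposition and complex
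conjugation of operators refer to the variable $y$.

For $a\in L^2(\R^2)$ let $\Op(a)$ be the Weyl quantization of $a(y/L,k)$. Its Hilbert--Schmidt norm is
given by $\|\Op(a)\|_2^2=\frac{L}{2\pi}\int|a|^2$. We write $A\sim a$ if
$\|A-\Op(a)\|_2=o(\sqrt L)$. Approximating by symbols in $C_c^\infty$, one obtains the usual rules. For
uniformly bounded families, $\sim$ respects sums, products and adjoints, and transposition sends $k$ to
$-k$. Moreover $L^{-1}\Tr A^*A'\to\frac1{2\pi}\int\bar aa'$ if $A\sim a$ and $A'\sim a'$.

An antisymmetric Hilbert--Schmidt operator $\K$ defines a quasi-free unit vector
\[
\Psi_\K\propto\exp\Big(\frac12\int\K(y,y')a^*(y)a^*(y')\,dy\,dy'\Big)\Omega .
\]
Its one-particle density and pairing matrix are $\gamma=(1+\K\K^*)^{-1}\K\K^*$ and
$\alpha=(1+\K\K^*)^{-1}\K$, so that $\gamma^2+\alpha\alpha^*=\gamma$. We refer to \cite{BLS} for
quasi-free states.

\begin{definition}\label{kernel}
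A family $\K$ is a pair kernel with profile $\vartheta$ if the following conditions hold.
\begin{description}
\item[i)] $\gamma\sim\vartheta$ with $\vartheta(y,k)=\vartheta(y,-k)$, and $\alpha\sim\beta$ for some
$\beta$.
\item[ii)] $\Tr\gamma\,(1+|y/L|^{1/2}+|k|^{1/2})\le CL$.
\end{description}
\end{definition}

It follows that $0\le\vartheta\le1$, that $|\beta|^2=\vartheta(1-\vartheta)$, and that
$\nu:=\vartheta/2\pi$ is integrable. For example, if $K\in C_c^\infty(\R^2)$ is odd in $k$, then
$\Op(K)$ is a pair kernel with profile $|K|^2/(1+|K|^2)$.

\begin{lemma}\label{bern}
For bounded selfadjoint $f$ we have
$\langle\Psi_\K,e^{d\Gamma(f)}\Psi_\K\rangle\le\exp\big(\frac12\Tr\gamma(e^{2f}-1)\big)$.
\end{lemma}
\begin{proof}
By approximation we may work in finite dimensions. Put $g=e^f-1$. By Wick's theorem the square of the
left hand side is $\det(1+Z)$, where
\[
Z=\begin{pmatrix}\gamma g&\alpha\bar g\\-\alpha^*g&\bar\gamma\bar g\end{pmatrix}.
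\]
Now use $|\det(1+Z)|\le\exp(\mathrm{Re}\Tr Z+\frac12\|Z\|_2^2)$, together with $\Tr Z=2\Tr\gamma g$ and
$\|Z\|_2^2=2\Tr\gamma g^2$.
\end{proof}

\subsection{Wave packets}

Put $\eta=L^{-1/2}$ and $\Lambda=\pi\eta\mathbb Z\times\eta\mathbb Z$. Choose a real
$\zeta\in C_c^\infty(-1,1)$ with $\sum_{j\in\mathbb Z}\zeta(\cdot-j)^2=1$, and define
\[
e_\lambda(k)=(2\eta)^{-1/2}\,\zeta\big((k-q)/\eta\big)\,e^{-iLyk},\qquad\lambda=(y,q)\in\Lambda .
\]
By Parseval's identity, $(Jf)_\lambda=\langle e_\lambda,f\rangle$ is an isometry
$J:L^2(\R)\to\ell^2(\Lambda)$. The vector $\widetilde\Psi:=\Gamma(J)\Psi_\K$ is quasi-free, with
matrices $\tilde\gamma=J\gamma J^*$ and $\tilde\alpha=J\alpha J^T$.

In the variables $(y/L,k)$ the packets have width $O(\eta)$. Hence $\|J\Op(a)-aJ\|_2=o(\sqrt L)$ for
$a\in C_c^\infty$. If $f$ is bounded and almost everywhere continuous, it follows that
\begin{equation}\label{symb}
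A\sim a\quad\Longrightarrow\quad J^*fJ\,A\sim fa ,
\end{equation}
and that $J^*fJ\sim f$ if $f$ also has compact support. Parseval's identity further gives
$J^*y^2J\le C(1+(y/L)^2)$ and $J^*q^2J\le C(1+k^2)$. By operator concavity of the fourth root,
condition ii) therefore implies
\begin{equation}\label{mom}
\sum_\lambda\tilde\gamma_{\lambda\lambda}(1+|\lambda|^{1/2})\le CL .
\end{equation}

The Fock space over $\ell^2(\Lambda)$ has the occupation number basis $|X\rangle$, labelled by finite
sets $X\subset\Lambda$. We put $\nu_X=L^{-1}\sum_{\lambda\in X}\delta_\lambda$ and
$\omega(\lambda)=\log(e+|\lambda|)$.

\begin{lemma}\label{typ}
Let $\OO_1,\dots,\OO_p$ be a partition of $\R^2$ into sets whose boundaries are null sets, and let
$m_L=e^{o(L)}$. There are collections $\X_L$ of sets $X$, with associated projections $P$, such that:
\begin{description}
\item[a)] $\X_L$ is defined by separate conditions on the sets $X\cap\OO_a$;
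\item[b)] $m_L\|(1-P)\widetilde\Psi\|\to0$;
\item[c)] for any choice of $X_L\in\X_L$ we have $\nu_{X_L}\to\nu$ weakly and
$\nu_{X_L}(\omega)\to\nu(\omega)$.
\end{description}
\end{lemma}
\begin{proof}
Let $f_1=\omega$, and let $f_2,f_3,\dots$ be dense in $C_c(\R^2)$. Take $f=f_i1_{\OO_a}$. By
(\ref{symb}) and (\ref{mom}), the mean of $\nu_X(f)$ in $\widetilde\Psi$ tends to $\nu(f)$. For small
$|s|$, Lemma \ref{bern} (applied to truncations of $f$) and (\ref{mom}) give
$\log\langle e^{sL\nu_X(f)}\rangle\le sL\langle\nu_X(f)\rangle+Cs^2L$. So any fixed deviation has
exponentially small probability. Define $\X_L$ by
$|\nu_X(f_i1_{\OO_a})-\nu(f_i1_{\OO_a})|\le1/r_L$ for all $a$ and all $i\le r_L$, where $r_L\to\infty$
slowly enough.
\end{proof}

\subsection{Entanglement between regions of phase space}

Let $h(p)=-p\log p-(1-p)\log(1-p)$. For $\OO\subset\R^2$ we write $\OO^r$ for its image under
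$k\mapsto-k$, and we define
\begin{equation}\label{s}
\mathfrak s(\OO)=\frac1{2\pi}\int_{\OO\setminus\OO^r}h(\vartheta(y,k))\,dy\,dk .
\end{equation}

\begin{proposition}\label{freeent}
Let $\partial\OO$ be a null set, and consider Schmidt ranks with respect to the modes inside and outside
$\OO$. For every $\delta>0$ there is $\epsilon>0$ such that for large $L$:
\begin{description}
\item[a)] $\widetilde\Psi$ is within $e^{-\epsilon L}$ of a vector of rank at most
$e^{(\mathfrak s(\OO)+\delta)L}$;
\item[b)] $|\langle\Xi,\widetilde\Psi\rangle|\le e^{-\epsilon L}\|\Xi\|$ for all $\Xi$ of rank at most
$e^{(\mathfrak s(\OO)-\delta)L}$.
\end{description}
\end{proposition}
\begin{proof}
The reduced state is quasi-free. Its eigenvalues are therefore the probabilities of the outcomes of
independent Bernoulli variables with parameters $p_j\le\frac12$, see \cite{BLS,Pe}. The numbers
$q_j=p_j(1-p_j)$, each counted twice, are the squared singular values of
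\[
\mathcal B=1_\OO\begin{pmatrix}\tilde\gamma&\tilde\alpha\\
\tilde\alpha^*&-\overline{\tilde\gamma}\end{pmatrix}1_{\OO^c}.
\]
The diagonal entries of $\mathcal B\mathcal B^*$ are at most $\tilde\gamma_{\lambda\lambda}$. Concavity,
H\"older's inequality and (\ref{mom}) give
\begin{equation}\label{tail}
\sum_jq_j^{9/10}\le\sum_\lambda\tilde\gamma_{\lambda\lambda}^{9/10}\le CL .
\end{equation}
Put $E=J^*1_\OO J$. By (\ref{symb}), $\Tr E\gamma(1-E)\gamma=o(L)$, so the diagonal blocks of
$\mathcal B$ are negligible. For $m\ge1$ we obtain
\[
\frac1L\sum_jq_j^m=\frac1L\Tr\big(E\alpha(1-\bar E)\alpha^*\big)^m+o(1)\longrightarrow
\frac1{2\pi}\int_{\OO\setminus\OO^r}\big(\vartheta(1-\vartheta)\big)^m .
\]
Now $h(p)$ is a continuous function of $q=p(1-p)$ which is $o(q^{9/10})$ at zero. Polynomial
approximation and (\ref{tail}) yield $L^{-1}\sum_jh(p_j)\to\mathfrak s(\OO)$.

Minus the logarithm of the probability of the outcome is a sum of independent variables $Z_j\ge0$ with
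means $h(p_j)$. By (\ref{tail}), $\sum_j\mathbb E\,Z_j^2e^{Z_j/20}\le CL$. Bernstein's inequality shows
that the eigenvalues outside $[e^{-(\mathfrak s+\delta/2)L},e^{-(\mathfrak s-\delta/2)L}]$ have
exponentially small total weight. This implies a) and b).
\end{proof}

\section{The deformed model}\label{def}

\subsection{The deformation procedure}

Fix $c>0$ and put
\[
R(k)=\frac{c+ik}{\sqrt{c^2+k^2}}=e^{i\arctan(k/c)},\qquad\varphi(k)=\frac{2c}{c^2+k^2}.
\]
Following \cite{A}, we deform the creation operators according to
$a_R^*(k)=a^*(k)\Gamma(R(k-\cdot))$. They obey the Zamolodchikov--Faddeev relations with the scattering
function $-R(k)^2=(k-ic)/(k+ic)$, and
\[
a_R^*(f_1)\cdots a_R^*(f_n)\Omega=\sqrt{n!}\,P_n^-\big(D_n\,\hat f_1\otimes\dots\otimes\hat f_n\big),
\qquad D_n(k)=\prod_{i<j}R(k_i-k_j),
\]
where $P_n^-$ is the antisymmetrizer.

We identify the $n$-particle space of a Bose gas with $L^2(C_n)$, where $C_n=\{x_1<\dots<x_n\}$. On the
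Bose Fock space $\mathcal H=\bigoplus_nL^2(C_n)$ we consider the Lieb--Liniger Hamiltonian \cite{LL}
\[
H=-\frac12\sum_j\partial_j^2+c\sum_{i<j}\delta(x_i-x_j).
\]
The deformed operators define a map $W:\mathcal H\to\F$, which is given together with its adjoint by
\begin{equation}\label{W}
W\psi=\sqrt{n!}\,P_n^-(D_n\hat\psi),\qquad W^*\Psi=\sqrt{n!}\;1_{C_n}\,(\overline{D_n}\Psi)^\vee .
\end{equation}
This is the expansion in Bethe eigenfunctions. Their orthonormality and completeness
\cite[Ch.~4]{Ga}, \cite{HO} state that \emph{$W$ is unitary and $WHW^*=d\Gamma(k^2/2)$}. We use no other
result on the Bethe ansatz.

The Bethe amplitudes of physical states contain factors which depend collectively on all rapidities. To
allow for them, put $B=L^{2/3}$. Consider a function of $n\le ML$ variables which are divided into $p$
groups, with $M$ and $p$ fixed. We call it \emph{almost separable} if, on $[-2B,2B]^n$, it differs by
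$O(e^{-KL})$ for every $K$ from a sum of $e^{o(L)}$ products of $p$ bounded functions, each of which is
a symmetric function of one group. All bounds are meant to be uniform in $n$ and in the division.

\begin{definition}\label{coll}
A collective factor is a family of symmetric functions $F(k_1,\dots,k_n)$, $n\ge0$, with
$\sup|F|\le e^{o(L)}$, such that for every $M$ and $n\le ML$:
\begin{description}
\item[i)] $F$ is analytic and bounded by $L^{CL}$ for $|\mathrm{Re}\,k_j|<3B$,
$|\mathrm{Im}\,k_j|<3\eta$;
\item[ii)] $F$ is almost separable for every division into a fixed number of groups.
\end{description}
\end{definition}

\begin{definition}\label{pair}
A family of unit vectors $\psi\in\mathcal H$ is a pair state with profile $\vartheta$ if
\begin{equation}\label{energy}
\langle\psi,(H+\N)^{2/5}\psi\rangle\le CL^{2/5}
\end{equation}
and if there are a pair kernel $\K$ with profile $\vartheta$ and a collective factor $F$ such that
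\[
\|W\psi-e^{i\Theta}F\Psi_\K\|\to0,\qquad\Theta=\sum_{i<j}\arctan\frac{k_i+k_j}{c+2/L}.
\]
\end{definition}

The simplest examples have $F=1$ and $\K=\Op(K)$ as above. The phase $\Theta$ only fixes the origin of
the variable $y$, see (\ref{xi}) below.

\subsection{Properties of the deformation}

Let $\psi$ be a pair state and $\nu=\vartheta/2\pi$. The quasiparticle trajectories are described by the
fixed point equation of H\"ubner and Doyon \cite{HD},
\begin{equation}\label{fp}
N_t(x,k)=\int_{-\infty}^{Y_t(x,k)}\nu(y,k)\,dy,\qquad Y_t(x,k)=x-tk+(\varphi*N_t)(x,k).
\end{equation}
Convolutions act on the variable $k$. We need this equation under weaker assumptions than those of
\cite{HD}.

\begin{lemma}\label{fix}
\begin{description}
\item[a)] If $0\le u\in L^1(\R)$ and $u\le\frac1{2\pi}\varphi*u$, then $u=0$.
\item[b)] For all $t,x$, Equation (\ref{fp}) has a unique solution $N_t(x,\cdot)\in L^1(\R)$. The
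function $Y_t$ is continuous in $k$ and increasing in $x$, and $Y_0$ is even in $k$.
\end{description}
\end{lemma}
\begin{proof}
a) Both sides have the same integral, so they are equal. The Fourier transform of $\varphi/2\pi$ is
$e^{-c|s|}$, which is less than $1$ for $s\ne0$. Hence $u=0$.

b) The right hand side of the first equation is increasing in $N_t$ and bounded by $\int\nu\,dy$.
Iteration starting from $0$ thus gives a solution. If $N,N'$ are solutions at points $x\le x'$, then
$\nu\le1/2\pi$ implies $(N-N')_+\le\frac1{2\pi}\varphi*(N-N')_+$. By a), $N\le N'$. This gives
monotonicity and uniqueness, and uniqueness gives the symmetry of $Y_0$.
\end{proof}

The next lemma shows that the deformation creates little entanglement between groups of particles.

\begin{lemma}\label{sep}
Let $\Phi=\sum_{i,j}\kappa_{ij}(k_i,k_j)$, where $\kappa_{ij}$ depends only on the groups of $i$ and
$j$. Suppose that $\kappa_{ij}$ is analytic and bounded by $L^C$ when both variables satisfy
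$|\mathrm{Re}\,k|<3B$, $|\mathrm{Im}\,k|<c/4$. Let $f$ be entire, with $|f(v)|\le e^{C|v|}$ everywhere
and $|f|\le L^{CL}$ within distance $2$ of $\Phi([-2B,2B]^n)$. Then $f(\Phi)$ is almost separable.
\end{lemma}
\begin{proof}
Truncating the Chebyshev series of $\kappa_{ij}$ on $[-2B,2B]^2$ at degree $d$ causes an error
$L^Ce^{-d/CB}$. The choices $d=L^{4/5}$ and $d=L^2$ give functions $\Phi_1,\Phi_2$ with
$|\Phi-\Phi_1|\le e^{-L^{0.11}}$ and $|\Phi-\Phi_2|\le e^{-L^{1.3}}$. They are quadratic polynomials in
$O(L^{4/5})$, respectively $O(L^2)$, power sums of the individual groups. By Cauchy's estimates,
\[
f(\Phi)=\sum_{j\le L^{0.95}}\frac{f^{(j)}(\Phi_1)}{j!}(\Phi_2-\Phi_1)^j+O(e^{-L^{1.05}}).
\]
Since $|\Phi_1|\le L^C$, we may replace each $f^{(j)}$ by its Taylor polynomial of degree $L^{C'}$,
with a total error $O(e^{-L^2})$. The result is a combination of at most
$L^{CL^{4/5}}L^{CL^{0.95}}=e^{o(L)}$ monomials in the power sums. Each monomial is a product over the
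groups.
\end{proof}

We now fix $t$ and points $b_1<\dots<b_{p-1}$. They divide $\R$ into intervals $I_1,\dots,I_p$, and they
divide phase space into the sets
\[
\OO_a=\{(y,k):Y_t(b_{a-1},k)\le y<Y_t(b_a,k)\},\qquad Y_t(b_0,k):=-\infty,\quad Y_t(b_p,k):=\infty .
\]
Let $A$ be a union of some of the bounded intervals $I_a$, and let $\OO_t(A)$ be the union of the
corresponding $\OO_a$. The space $\mathcal H$ factorizes according to $LA$ and its complement. The Fock
space over $\ell^2(\Lambda)$ factorizes according to $\OO_t(A)$ and its complement. An operator between
these spaces has \emph{Schmidt rank} at most $r$ if it is a sum of $r$ tensor products. Such an
operator, and also its adjoint, multiplies the Schmidt rank of vectors by at most $r$.

Let $\chi\in C_c^\infty(-2,2)$ satisfy $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Take $P$ from Lemma
\ref{typ} with $m_L=\sup|F|$, and put
\[
G=e^{-iLt\sum_jk_j^2/2}\,e^{i\Theta}F\prod_j\chi(k_j/B),\qquad T=W^*G\,\Gamma(J)^*P .
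\]
By (\ref{energy}), all rapidities in $W\psi$ lie in $[-B,B]$ with probability tending to one. Hence
\begin{equation}\label{T}
\|e^{-iLtH}\psi-T\widetilde\Psi\|\to0,\qquad\|T\|\le e^{o(L)} .
\end{equation}

\begin{proposition}\label{rank}
For every $\delta'>0$ and large $L$ there is an operator $T'$ of Schmidt rank at most $e^{\delta'L}$
with $\|T-T'\|\le e^{-L}$.
\end{proposition}
\begin{proof}
\emph{Step 1: Colorings.} Let $X\in\X_L$ and $n=|X|$. By Lemma \ref{typ} c), $n\le ML$ for a fixed $M$.
For an enumeration $\bl=(\lambda_1,\dots,\lambda_n)$ of $X$, with $\lambda_j=(y_j,q_j)$, let $\psi_\bl$
be the inverse Fourier transform of $\overline{D_n}G\,e_{\lambda_1}\otimes\dots\otimes e_{\lambda_n}$.
By (\ref{W}),
\[
T|X\rangle=1_{C_n}\sum_\bl\sgn(\bl)\,\psi_\bl .
\]
Split $C_n$ into the sets $C_{\mathbf n}$ on which exactly $n_a$ particles lie in $LI_a$. Given
$\mathbf n$ and $\bl$, give the first $n_1$ packets the color $1$, the next $n_2$ the color $2$, and so
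on. Call a packet of color $a$ \emph{misplaced} if it does not lie in $\OO_a$. For small $\delta>0$
write $T=T_0+T_1$, where $T_0$ contains the terms $1_{C_{\mathbf n}}\psi_\bl$ with at most $\delta L$
misplaced packets.

\emph{Step 2: Localization of $\psi_\bl$.} The oscillating factors in $\hat\psi_\bl$ combine to
$e^{-i\sigma}$, where
\[
\sigma(k)=\sum_{i<j}\arctan\frac{k_i-k_j}c-\Theta+L\sum_j\Big(y_jk_j+\frac t2k_j^2\Big).
\]
Define $\xi_j=L^{-1}\partial_j\sigma(q)$. Since $\nu_X\to\nu$ and $\nu$ is even in $k$, we have
uniformly in $X$, $\bl$ and $j$
\begin{equation}\label{xi}
\xi_j=y_j+tq_j-\frac1L\sum_{l<j}\varphi(q_j-q_l)+o(1).
\end{equation}
These are the classical positions found in \cite{DH}.

Put $k=q+\eta\kappa$. For complex $|\kappa_j|\le2$, the function $\sigma$ differs from its linearization
at $q$ by $O(n^2\eta^2+nL\eta^2)=O(L)$. After the linear phase has been removed, $\hat\psi_\bl$ is
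therefore, apart from its normalization, a product of smooth cutoffs in the single variables
$\kappa_j$ and of an analytic function bounded by $L^{CL}$. Apply $\prod_j(1-\partial_{\kappa_j}^2)^K$
and use Cauchy's estimates and Plancherel's theorem. For every integer $K$ this gives
\begin{equation}\label{loc}
\Big\|\prod_j\big(1+L(x_j/L-\xi_j)^2\big)^K\psi_\bl\Big\|\le C_K^L\,L^{CL},
\end{equation}
where $C$ does not depend on $K$.

\emph{Step 3: The norm of $T_1$.} We claim that there is $\delta_1>0$ with the following property for
large $L$. If $(\mathbf n,\bl)$ contributes to $T_1$ and $x\in C_{\mathbf n}$, then
$|x_j/L-\xi_j|>\delta_1$ for at least $\delta_1L$ indices $j$.

Otherwise there is a sequence of such data along which $x_j/L-\xi_j=o(1)$ for all but $o(L)$ indices.
Fix $a<p$ and put $m=n_1+\dots+n_a$. Along a subsequence, $L^{-1}\sum_{j\le m}\delta_{\lambda_j}$
converges weakly to a measure $\nu'\le\nu$. Let $N$ be its marginal in $k$. For $j\le m$ we have
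$x_j<Lb_a$, and the sum in (\ref{xi}) is at most the sum over $l\le m$, because $\varphi>0$. For $j>m$
both inequalities are reversed. Consequently $\nu'$ is supported in
\[
\{(y,k):y\le b_a-tk+\varphi*N(k)\},
\]
and $\nu-\nu'$ is supported in the closure of the complement. The common boundary is a null set. Thus
$N$ solves (\ref{fp}), and by Lemma \ref{fix} the measure $\nu'$ is the restriction of $\nu$ to
$\OO_1\cup\dots\cup\OO_a$. As this holds for all $a$, only $o(L)$ packets are misplaced. This
contradiction proves the claim.

By (\ref{loc}), every term of $T_1$ has norm at most $C_K^LL^{CL}(\delta_1^2L)^{-K\delta_1L}$. There are
at most $L^{CL}$ pairs $(\mathbf n,\bl)$ for each $X$. Since $\sum_{\lambda\in X}\omega(\lambda)\le CL$,
we also have $|\X_L|\le e^{3CL}\prod_\lambda(1+e^{-3\omega(\lambda)})\le e^{C'L}$. Choosing $K$ large,
we get $\|T_1\|\le e^{-2L}$.

\emph{Step 4: The rank of $T_0$.} Write $D_n=D_{\mathbf n}\prod_aD_{n_a}$, where $D_{\mathbf n}$
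contains the factors $R(k_i-k_j)$ with $i,j$ of different colors. Let $\Pi_a$ be the projection onto
wave functions with all particles in $LI_a$. The enumerations which belong to a fixed coloring
$X=X_1\sqcup\dots\sqcup X_p$ add up to
\begin{equation}\label{col}
\pm\Big(\bigotimes_a\Pi_aW^*\Big)\,\overline{D_{\mathbf n}}\,G\,
\Big(\bigotimes_a\Gamma(J)^*|X_a\rangle\Big).
\end{equation}
By Lemma \ref{sep} and Definition \ref{coll}, $\overline{D_{\mathbf n}}G$ is almost separable. We
replace it by its separable approximation, supported in $[-2B,2B]^n$, and call the resulting operator
$T'$. There are only $e^{CL}$ colored sets $X$, so $\|T_0-T'\|\le e^{-2L}$.

Now fix $\mathbf n$, the set $E$ of misplaced packets and their colors. Then
$X_a=((X\cap\OO_a)\setminus E)\cup E_a$ with fixed sets $E_a$. Up to a constant, the sign in (\ref{col})
is a product of signs attached to the single modes in $X\setminus E$. Together with Lemma \ref{typ} a),
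this shows that $|X\rangle\mapsto\pm\bigotimes_a|X_a\rangle$, restricted to the admissible $X$, is a
tensor product. Hence the corresponding part of $T'$ has Schmidt rank $e^{o(L)}$.

It remains to count these parts. By Lemma \ref{typ} c), $\omega$ is uniformly integrable. So
$|E|\le\delta L$ implies $\sum_E\omega\le\epsilon(\delta)L$ for large $L$, where $\epsilon(\delta)\to0$
as $\delta\to0$. The number of colored sets $E$ is therefore at most
\[
(p/\delta)^{\delta L}e^{3\epsilon(\delta)L}\prod_\lambda\big(1+\delta e^{-3\omega(\lambda)}\big)
\le\exp\big(L[\delta\log(p/\delta)+3\epsilon(\delta)+C\delta]\big).
\]
The number of choices of $\mathbf n$ is polynomial in $L$. Taking $\delta$ small completes the proof.
\end{proof}

\subsection{The growth of entanglement}

Let $S_L(t,A)$ be the von Neumann entropy of the restriction of $e^{-iLtH}\psi$ to the region $LA$.

\begin{theorem}\label{main}
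Let $c>0$ and let $\psi$ be a pair state with profile $\vartheta$. For every $t\in\R$ and every finite
union $A$ of bounded intervals,
\begin{equation}\label{formula}
\lim_{L\to\infty}\frac{S_L(t,A)}L
=\frac1{2\pi}\int_{\OO_t(A)\setminus\OO_t(A)^r}h(\vartheta(y,k))\,dy\,dk .
\end{equation}
\end{theorem}
\begin{proof}
Let $\mathfrak s$ be the right hand side, and let $\pi_1\ge\pi_2\ge\dots$ be the eigenvalues of the
reduced state. We regard the index $i$ as a random variable with law $(\pi_i)$. Recall that
$\sum_{i\le r}\pi_i$ is the largest squared overlap of $e^{-iLtH}\psi$ with a unit vector of Schmidt
rank at most $r$.

Fix $\delta>0$ and take $T'$ from Proposition \ref{rank} with $\delta'=\delta$. By (\ref{T}) and
Proposition \ref{freeent} a), $e^{-iLtH}\psi$ is within $o(1)$ of a vector of rank at most
$e^{(\mathfrak s+2\delta)L}$. If $\Xi$ is a unit vector of rank at most $e^{(\mathfrak s-2\delta)L}$,
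then Proposition \ref{freeent} b) gives
\[
|\langle\Xi,e^{-iLtH}\psi\rangle|\le|\langle T'^*\Xi,\widetilde\Psi\rangle|+o(1)
\le e^{o(L)-\epsilon L}+o(1).
\]
Hence $L^{-1}\log i\to\mathfrak s$ in probability.

Next we show uniform integrability. Let $H_A$ be the sum of the particle number and the Neumann kinetic
energy in $LA$. Then $H_A\le H+\N$ as forms. By operator monotonicity and (\ref{energy}), the reduced
state gives weight at most $CE^{-2/5}$ to $\{H_A>EL\}$. The partition function of the free Bose gas
satisfies $\log\Tr e^{-\tau H_A}\le CL\tau^{-1/2}$ for $\tau\le1$. With $\tau=E^{-2/3}$, $E\ge1$, we see
that the subspace $\{H_A\le EL\}$ has dimension at most $\exp(CLE^{1/3})$. So $L^{-1}\log i$ exceeds
$u$ with probability at most $Cu^{-6/5}$, and $L^{-1}\mathbb E\log i\to\mathfrak s$.

Finally, $\pi_i\le1/i$ and the positivity of relative entropy give, for all $\epsilon>0$,
\[
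\mathbb E\log i\le S_L(t,A)\le(1+\epsilon)\,\mathbb E\log i+\log\sum_ii^{-1-\epsilon}.
\]
This proves (\ref{formula}).
\end{proof}

The curves on which $Y_t(x,k)$ is constant are the characteristics of generalized hydrodynamics. Along a
time slice $dy=2\pi\rho_s\,dx$, where $\rho_s$ is the density of states \cite{HD}. Since $Y_0$ is even,
$(y,k)$ and $(y,-k)$ start from the same point. Thus (\ref{formula}) integrates the Yang--Yang entropy
$\rho_sh(\vartheta)$ over those pairs which have exactly one member in $A$ at time $t$. This is the
formula of \cite{ABF}. It vanishes at $t=0$. On scales on which the state is homogeneous, it reduces to
(\ref{AC}).

\begin{corollary}\label{hom}
Suppose that $\vartheta\le C(1+|k|)^{-4}$, and that for almost all $k$ the function
$\vartheta(\cdot,k)$ is continuous at $Y_0(x_0,k)$, with value $\vartheta_0(k)$. Define $\rho_s$ and $v$
by
\[
2\pi\rho_s=1+\varphi*(\vartheta_0\rho_s),\qquad 2\pi\rho_sv=k+\varphi*(\vartheta_0\rho_sv).
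\]
Then, for $t,\ell>0$,
\[
\lim_{\delta\to0}\lim_{L\to\infty}\frac{S_L(\delta t,(x_0,x_0+\delta\ell))}{\delta L}
=\int dk\,\rho_s(k)\,h(\vartheta_0(k))\min\{2|v(k)|t,\ell\}.
\]
\end{corollary}
\begin{proof}
Put $u_\delta=\delta^{-1}(N_{\delta t}(x_0+\delta x,\cdot)-N_0(x_0,\cdot))$. By (\ref{fp}),
$u_\delta=\nu_\delta\,(x-tk+\varphi*u_\delta)$, where $\nu_\delta(k)$ is the mean of $\nu(\cdot,k)$
between the two values of $Y$. We have $\nu_\delta\le\bar\nu:=\min\{1/2\pi,C(1+|k|)^{-4}\}$ and
$\|\varphi*\bar\nu\|_\infty<1$. Hence $u\mapsto\nu_\delta\,\varphi*u$ is a contraction of $L^1$,
uniformly in $\delta$. The same bound shows that $\rho_s$ and $v$ are well defined.

It follows that $u_\delta$ is bounded in $L^1$, and therefore $\nu_\delta\to\vartheta_0/2\pi$ almost
everywhere. This in turn gives $u_\delta\to\vartheta_0\rho_s(x-vt)$ in $L^1$, so that
\[
Y_{\delta t}(x_0+\delta x,k)=Y_0(x_0,k)+2\pi\rho_s(k)(x-v(k)t)\,\delta+o(\delta).
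\]
The functions $Y_0$ and $\rho_s$ are even in $k$, and $v$ is odd. At fixed $k$, the domain of
integration in (\ref{formula}) thus has length $2\pi\rho_s\delta\min\{2|v|t,\ell\}+o(\delta)$. This
length is at most $C\delta$, and dominated convergence applies.
\end{proof}

\subsection{The condensate}

We close with an initial state which is defined without reference to the Bethe ansatz. Put $\mu=1/L$ and
$\phi(x)=\sqrt{2\mu}\,e^{-\mu x}1_{x>0}$. Let $\psi_n$ be the product state $\phi^{\otimes n}$, where
$n$ is even and $n/L\to m>0$. We write $u_j=\mu+ik_j$, and probabilities refer to the density
$|W\psi_n|^2$.

The following overlap is known from the half-flat solution of the KPZ equation \cite{LC}. We include a
proof in our conventions.

\begin{lemma}\label{overlap}
For all $n$, even or odd,
\[
W\psi_n=\Big(\frac\mu\pi\Big)^{n/2}\prod_j\frac1{u_j}\prod_{i<j}\frac{u_i-u_j}{u_i+u_j}\cdot\mathcal M,
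\qquad\mathcal M=\prod_{i<j}\frac{c+u_i+u_j}{|c+u_i-u_j|}.
\]
\end{lemma}
\begin{proof}
On $C_n$ we have $\hat\psi_n=\sqrt{n!}\,(\mu/\pi)^{n/2}\prod_j(u_j+\dots+u_n)^{-1}$. Sort the
permutations in (\ref{W}) by their first entry. By induction on $n$, the claim reduces to
\[
\sum_au_a\prod_{j\ne a}\frac{(c+u_a-u_j)(u_a+u_j)}{(u_a-u_j)(c+u_a+u_j)}=\sum_au_a .
\]
The terms on the left are the residues at $v=u_a+c/2$ of the odd function
\[
\frac vc\prod_j\frac{v^2-(u_j-c/2)^2}{v^2-(u_j+c/2)^2}.
\]
The residues at the opposite points are the same, and the coefficient of $1/v$ at infinity is
$2\sum_au_a$.
\end{proof}

For $c\to\infty$ the factor $\mathcal M$ tends to $1$, and $W\psi_n$ becomes the Fourier transform of
$\prod_{i<j}\sgn(y_j-y_i)\,\phi^{\otimes n}$. For even $n$ this is a Pfaffian. Hence $W\psi_n$ is
proportional to $\mathcal M$ times the $n$-particle component of $\Psi_{\mathsf S}$, where
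\[
\mathsf S(y,y')=\sgn(y'-y)\,e^{-\mu(y+y')}1_{y,y'>0}.
\]
The phase of $\mathcal M$ is $\Theta$. Its modulus can be as large as $e^{\mathrm{const}\cdot L^2}$. The
next lemma controls it, using analyticity in a half-plane, the property which also underlies
wedge-locality in \cite{A}. Put
\[
\Sigma(s)=\sum_j\sin k_js,\qquad\Upsilon(s)=\sum_j\cos k_js .
\]

\begin{lemma}\label{odd}
The states $\psi_n$ satisfy (\ref{energy}). With probability tending to one,
\[
\int_0^\infty e^{-cs}\,\Sigma(s)^2\,\frac{ds}s\le L^{9/10}.
\]
\end{lemma}
\begin{proof}
Replace the jump of $\phi$ by a linear ramp of length $r\le1$ and normalize. The resulting product state
has squared distance at most $Cr$ from $\psi_n$, and its energy is at most $C(L+1/r)$. Taking
$r=(EL)^{-1/2}$, we find that $H>EL$ has probability at most $CE^{-1/2}$ for $E\ge1$. This proves
(\ref{energy}). The total momentum $\sum_jk_j$ has a Cauchy distribution of width $n\mu$. So we may
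assume that $\sum_jk_j^2\le L^{1.02}$ and $|\sum_jk_j|\le\log L$.

For fixed $k_1,\dots,k_n$, the function
\[
b(u)=\frac1u\prod_j\frac{(u-u_j)(c+u+u_j)}{(u+u_j)(c+u-u_j)}
\]
belongs to the Hardy space of the half-plane $\mathrm{Re}\,u>\mu$. By Lemma \ref{overlap},
$|W\psi_{n+1}|^2=\frac\mu\pi|b(\mu+ik)|^2|W\psi_n|^2$, where $k$ is the additional variable. Both
densities are normalized, so $\mathbb E\int|b(\mu+ik)|^2dk=\pi L$. With probability tending to one this
integral is at most $L^2$. Then $|b|\le CL$ on the line $\mathrm{Re}\,u=\mu+a$, where $a=c/4$. Put
\[
g(k)=\frac12\log\frac{(a+c)^2+k^2}{a^2+k^2},\qquad U(\kappa)=\sum_j\big(g(\kappa+k_j)-g(\kappa-k_j)\big).
\]
For $u=\mu+a+i\kappa$ we have $\log|u\,b(u)|=U(\kappa)+O(n\mu)$. Hence $U(\kappa)\le C\log(L+|\kappa|)$.
As $U$ is odd, the same bound holds for $|U|$. Moreover $|U(\kappa)|\le Cn/\kappa^2$ for
$|\kappa|\ge2L^{0.51}$. It follows that $\int U^2\le L^{0.52}$. On the other hand,
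\[
U(\kappa)=-2\int_0^\infty\frac{e^{-as}(1-e^{-cs})}s\,\Sigma(s)\sin\kappa s\,ds ,
\]
so Plancherel's theorem gives $\int_0^\infty e^{-cs}\Sigma^2ds\le CL^{0.52}$. The range $s\ge L^{-1/3}$
therefore contributes $O(L^{0.86})$ to the integral in the lemma. For smaller $s$ we use
$|\Sigma(s)|\le s\log L+s^2L^{1.02}$, which gives a contribution $O(L^{0.71})$.
\end{proof}

\begin{lemma}\label{ref}
Let $w_L(k)$ be even and positive on $\R$, analytic and uniformly bounded in a fixed strip around $\R$,
and uniformly convergent to $w$ on $\R$. Then $\K=w_L\mathsf Sw_L$ is a pair kernel with profile
$\vartheta=|K|^2/(1+|K|^2)$, where $|K(y,k)|=2w(k)^2|k|^{-1}e^{-2y}1_{y>0}$.
\end{lemma}
\begin{proof}
By analyticity, $\|e^{\mu|y|/2}w_L1_{y>0}e^{-\mu y/2}\|\le C$. Normalize $\Psi_\K$ and $\Psi_{\mathsf S}$
for the moment so that their vacuum components are $1$. Then $\|\Psi_\K\|\ge1$ and
$\Psi_\K=\Gamma(w_L)\Psi_{\mathsf S}$. The $j$-particle component of
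$\Gamma(e^{\mu y/2})\Psi_{\mathsf S}$ has squared norm at most $L^j/j!$. Hence
$\|\Gamma(2e^{\mu|y|/2})\Psi_\K\|\le e^{CL}$, and Jensen's inequality gives
$\Tr\gamma(1+\mu|y|)\le CL$. Further,
\[
2\pi\,\hat{\mathsf S}(k,k')=\frac1{uu'}-\frac2{u(u+u')},\qquad\text{so that}\qquad
\int|\hat{\mathsf S}(k,k')|^2dk'\le\frac{CL}{k^2}.
\]
Since $\gamma\le\K\K^*$, this bounds the moment in $k$ and proves Definition \ref{kernel} ii).

For i), note that $\gamma$ and $\alpha$ are blocks of the orthogonal projection onto the graph of $\K$.
If $\K$ is changed by an operator of rank $r$ plus an operator $Z$, they change by at most
$C(\sqrt r+\|Z\|_2)$ in Hilbert--Schmidt norm. On an interval of length $\ell$, the kernel $\sgn(y'-y)$
is diagonalized by antiperiodic plane waves, with eigenvalues $2i/k$, $k\in\pi(2\mathbb Z+1)/\ell$.

Now split $\mathsf S$ at $y=y_0L$. The off-diagonal blocks have rank one. The substitution
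$y\mapsto e^{-2\mu y}/2\mu$ turns the block on $(y_0L,\infty)$ into the sign kernel with
$\ell=Le^{-2y_0}/2$. It is thus a sum of an operator of rank $O(\ell)$ and of an operator $Z$ with
$\|Z\|_2^2=O(\ell)$. In the block on $(0,y_0L)$ we remove the plane waves with $|k|<y_0^{-2}$, which is
a change of rank $O(L/y_0)$. What remains of $\K$ is uniformly bounded and has the symbol
$2iw^2k^{-1}e^{-2y}$, restricted to $0<y<y_0$ and $|k|\ge y_0^{-2}$. For this operator, the symbols of
$\gamma$ and $\alpha$ follow from the rules in Section \ref{free}. Letting $y_0\to\infty$ proves i).
\end{proof}

\begin{theorem}\label{bec}
There are a unique $z>0$ and a unique $N\in L^1(\R)$ such that
\begin{equation}\label{tba}
N(k)=\frac1{8\pi}\log\Big(1+\frac{z\,e^{4\varphi*N(k)}}{k^2(k^2+c^2/4)}\Big),\qquad\int N=m .
\end{equation}
The condensate $\psi_n$ is a pair state with the profile given by
\begin{equation}\label{prof}
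\frac\vartheta{1-\vartheta}=\frac{z\,e^{4\varphi*N(k)-4y}}{k^2(k^2+c^2/4)}\,1_{y>0}.
\end{equation}
In particular, Theorem \ref{main} applies to it, and so does Corollary \ref{hom} at every $x_0>0$.
\end{theorem}
\begin{proof}
If $(z,N)$ and $(z',N')$ solve (\ref{tba}) and $z\le z'$, then
$(N-N')_+\le\frac1{2\pi}\varphi*(N-N')_+$. Lemma \ref{fix} a) gives $N\le N'$. The masses are equal, so
$N=N'$ and $z=z'$. Existence will be obtained below.

The random measures $N_L=L^{-1}\sum_j\delta_{k_j}$ are tight by (\ref{energy}). Pass to a subsequence
along which their laws converge, and let $N$ be a point in the support of the limit. It has mass $m$,
and it is even by Lemma \ref{odd}. Put $\hat N(s)=\int\cos(ks)\,N(dk)$. We use the formula
\[
\log\frac{c'^2+k'^2}{c^2+k^2}=2\int_0^\infty\big(e^{-cs}\cos ks-e^{-c's}\cos k's\big)\frac{ds}s
\]
and complete a square. This gives $\mathcal M=\mathrm{const}\cdot e^{i\Theta}e^\Phi\prod_jw_L(k_j)$, with
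\begin{align*}
\Phi&=\frac12\int_0^\infty e^{-cs}\Big[(1+e^{-2\mu s})\Sigma^2
+(1-e^{-2\mu s})(\Upsilon-L\hat N)^2\Big]\frac{ds}s\ \ge0,\\
w_L(k)&=\big((c+2\mu)^2+4k^2\big)^{-1/4}
\exp\int_0^\infty e^{-cs}\,\frac{1-e^{-2\mu s}}{\mu s}\,\hat N(s)\cos ks\,ds .
\end{align*}
The functions $w_L$ satisfy the assumptions of Lemma \ref{ref}, with
$w^4=e^{4\varphi*N}/(c^2+4k^2)$. Put $\K=z_L^{1/2}w_L\mathsf Sw_L$, and choose $z_L$ so that the mean
particle number of $\Psi_\K$ is $n$. For fixed $z$ in place of $z_L$, Lemma \ref{ref} gives the profile
(\ref{prof}), whose mass increases continuously from $0$ to $\infty$ with $z$. The mean particle number
is increasing in $z$ as well. Hence $z_L$ converges to the value $z$ for which $\int\vartheta/2\pi=m$,
and $\K$ is a pair kernel with this profile.

Let $Q_n$ be the projection onto particle number $n$. Then
\begin{equation}\label{rep}
W\psi_n=\beta_L\,e^{i\Theta}e^\Phi Q_n\Psi_\K ,\qquad\beta_L>0 .
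\end{equation}
The number of pairs in $\Psi_\K$ is a sum of independent Bernoulli variables. Its mean $n/2$ is an
integer, and is therefore a most probable value \cite{Da}. Its variance is at most $n/2$, so
$\|Q_n\Psi_\K\|\ge1/CL$. Since $\Phi\ge0$, we conclude that $\beta_L\le CL$.

By Lemma \ref{odd}, with probability tending to one,
\begin{equation}\label{Phi}
\Phi\le L^{9/10}+L\int_0^\infty e^{-cs}(\Upsilon/L-\hat N)^2ds .
\end{equation}
The last integral is a continuous function of $N_L$ which vanishes at $N$. So for every $\delta>0$, on
an event of probability bounded away from zero, $N_L$ lies in an arbitrarily small neighborhood of $N$
and $\Phi\le\delta L$. By (\ref{rep}), this event has probability at least $e^{-3\delta L}$ in the state
$\Psi_\K$. But by Lemma \ref{bern}, in that state the integral of any $g\in C_c(\R)$ against $N_L$
concentrates exponentially at $\int g\,\vartheta\,dy\,dk/2\pi$. Hence $N=\int\vartheta\,dy/2\pi$, which
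is (\ref{tba}). By uniqueness, $N_L\to N$ in probability along the full sequence. Then (\ref{Phi}) shows
that $\Phi/L\to0$ in probability.

Choose integers $d=o(L)$ with $d\to\infty$ and $\Phi/d\to0$ in probability. Put
\[
f(v)=e^{-v}\sum_{j\le d}\frac{(2v)^j}{j!},\qquad F=\beta_Lf(\Phi)Q_n .
\]
For $v\ge0$ we have $0\le f(v)\le2^d$. Moreover, $e^{-v}f(v)$ is the probability that a Poisson variable
of mean $2v$ is at most $d$. Therefore $\sup|F|\le e^{o(L)}$, and
\[
\|W\psi_n-e^{i\Theta}F\Psi_\K\|^2=\mathbb E\big(1-e^{-\Phi}f(\Phi)\big)^2\to0 .
\]
In the domain of Definition \ref{coll} i), the imaginary parts of $\Sigma$ and $\Upsilon$ are at most
$n\sinh(3\eta s)$. Hence $\mathrm{Re}\,\Phi\ge-CL$ there, and also $|\Phi|\le L^3$. This gives
$|F|\le L^{CL}$. Finally, for fixed $n$ the function $\Phi$ is a two-body sum as in Lemma \ref{sep}, so
$F$ is almost separable. Thus $F$ is a collective factor.
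\end{proof}

At a point $x_0>0$, Equations (\ref{fp}) and (\ref{prof}) give
\[
\frac{\vartheta_0}{1-\vartheta_0}=\frac{z\,e^{-4x_0}}{k^2(k^2+c^2/4)}
\exp\Big(-\frac1{2\pi}\varphi*\log(1-\vartheta_0)\Big).
\]
This is the equation for the stationary state of the condensate quench which was found by the quench
action method in \cite{DWBC}. The right hand side in Corollary \ref{hom} is therefore the expression
predicted for this quench in \cite{AC2}.

\section{Conclusions and open questions}\label{concl}

We have shown that the quasiparticle picture gives the exact leading order of the entanglement entropy in
the repulsive Lieb--Liniger gas, for pair states and in particular for a condensate. The deformation has
two effects. It moves the boundary of the subsystem in phase space, as described by (\ref{fp}), and it
changes Schmidt ranks by a subexponential factor. The sum over permutations in the Bethe wave function
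is harmless, because a macroscopic violation of the classical equations is suppressed by every power of
$n!$.

Among product states we have treated only the exponential profile, for which the Bethe amplitude
factorizes. Other profiles, including a flat condensate on a ring, are not covered. Nor does the
argument determine R\'enyi entropies. These are governed by atypical rapidity distributions, and they are
expected not to follow the quasiparticle picture \cite{BKALC}. A proof of the formula proposed there
would require combining Proposition \ref{rank} with a large deviation analysis. Models with bound states
or with internal degrees of freedom also remain open.

\begin{thebibliography}{BKALC}
\bibitem[A]{A} S.~Alazzawi, Deformations of fermionic quantum field theories and integrable models,
Lett. Math. Phys. 103 (2013) 37.
\bibitem[ABF]{ABF} V.~Alba, B.~Bertini, M.~Fagotti, Entanglement evolution and generalised
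hydrodynamics: interacting integrable systems, SciPost Phys. 7 (2019) 005.
\bibitem[AC1]{AC1} V.~Alba, P.~Calabrese, Entanglement and thermodynamics after a quantum quench in
integrable systems, Proc. Natl. Acad. Sci. USA 114 (2017) 7947.
\bibitem[AC2]{AC2} V.~Alba, P.~Calabrese, Entanglement dynamics after quantum quenches in generic
integrable systems, SciPost Phys. 4 (2018) 017.
\bibitem[BKALC]{BKALC} B.~Bertini, K.~Klobas, V.~Alba, G.~Lagnese, P.~Calabrese, Growth of R\'enyi
entropies in interacting integrable models and the breakdown of the quasiparticle picture, Phys. Rev. X
12 (2022) 031016.
\bibitem[BLS]{BLS} V.~Bach, E.~H.~Lieb, J.~P.~Solovej, Generalized Hartree--Fock theory and the Hubbard
model, J. Stat. Phys. 76 (1994) 3.
\bibitem[CC]{CC} P.~Calabrese, J.~Cardy, Evolution of entanglement entropy in one-dimensional systems,
J. Stat. Mech. (2005) P04010.
\bibitem[Da]{Da} J.~N.~Darroch, On the distribution of the number of successes in independent trials,
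Ann. Math. Statist. 35 (1964) 1317.
\bibitem[DH]{DH} B.~Doyon, F.~H\"ubner, Towards an ab initio derivation of generalised hydrodynamics
from a gas of interacting wave packets, arXiv:2307.09307.
\bibitem[DWBC]{DWBC} J.~De Nardis, B.~Wouters, M.~Brockmann, J.-S.~Caux, Solution for an interaction
quench in the Lieb--Liniger Bose gas, Phys. Rev. A 89 (2014) 033601.
\bibitem[FC]{FC} M.~Fagotti, P.~Calabrese, Evolution of entanglement entropy following a quantum quench:
analytic results for the XY chain in a transverse magnetic field, Phys. Rev. A 78 (2008) 010306.
\bibitem[Ga]{Ga} M.~Gaudin, The Bethe Wavefunction, Cambridge University Press, 2014.
\bibitem[GL]{GL} H.~Grosse, G.~Lechner, Wedge-local quantum fields and noncommutative Minkowski space,
JHEP 11 (2007) 012.
\bibitem[HD]{HD} F.~H\"ubner, B.~Doyon, Existence and uniqueness of solutions to the generalized
hydrodynamics equation, arXiv:2411.04922.
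\bibitem[HO]{HO} G.~J.~Heckman, E.~M.~Opdam, Yang's system of particles and Hecke algebras, Ann. of
Math. 145 (1997) 139.
\bibitem[KB]{KB} K.~Klobas, B.~Bertini, Entanglement dynamics in Rule 54: exact results and
quasiparticle picture, SciPost Phys. 11 (2021) 107.
\bibitem[LC]{LC} P.~Le Doussal, P.~Calabrese, The KPZ equation with flat initial condition and the
directed polymer with one free end, J. Stat. Mech. (2012) P06001.
\bibitem[Le]{Le} G.~Lechner, Deformations of quantum field theories and integrable models, Commun.
Math. Phys. 312 (2012) 265.
\bibitem[LL]{LL} E.~H.~Lieb, W.~Liniger, Exact analysis of an interacting Bose gas I, Phys. Rev. 130
(1963) 1605.
\bibitem[Pe]{Pe} I.~Peschel, Calculation of reduced density matrices from correlation functions, J.
Phys. A 36 (2003) L205.
\end{thebibliography}

\end{document}
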